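# Testing Fourier sparsity with O(s log s + 1/ε) queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that $O(s\log s+1/\varepsilon)$ non-adaptive queries suffice to test whether a Boolean function has at most $s$ nonzero Fourier coefficients, or is $\varepsilon$-far in Hamming distance from every such Boolean function. The best previous bound was $\tilde O(s^4)$ for constant $\varepsilon$. We prove a matching lower bound for adaptive testers whenever $\varepsilon\le 1/(4s)$, so neither term can be improved.

We also estimate the distance to the class with $\tilde O(s/\varepsilon^2)$ queries, show that distribution-free testing takes $\tilde\Theta(s)$ queries for small constant $\varepsilon$, and determine the complexity of the Gur–Tamuz Booleanity problem to be $\Theta(s\log s)$. The main proof carries the idea of Bshouty's junta tester from variables to frequencies.

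## 1. Introduction

Every $f:\mathbb F_2^n\to\mathbb R$ has an expansion $f=\sum_\alpha \hat f(\alpha)\chi_\alpha$, where $\chi_\alpha(x)=(-1)^{\alpha\cdot x}$. The *spectrum* of $f$ is the support of $\hat f$. We call $f$ *$s$-sparse* if its spectrum has at most $s$ elements, and *Boolean* if its values are $\pm1$. Let $\mathcal S_s$ be the class of $s$-sparse Boolean functions, on whichever space is under discussion.

Write $\operatorname{dist}(f,g)=\Pr_x[f(x)\ne g(x)]$ for uniform $x$. An *$\varepsilon$-tester* queries a Boolean function $f$. With probability at least $2/3$, it accepts if $f\in\mathcal S_s$ and rejects if $\operatorname{dist}(f,\mathcal S_s)\ge\varepsilon$. Throughout, $s\ge2$, $0<\varepsilon\le1$, and $\log$ is to base 2.

### Previous results

**Testing.** Gopalan, O'Donnell, Servedio, Shpilka and Wimmer [GOSSW11] introduced the problem. For constant $\varepsilon$ they proved an upper bound of $\tilde O(s^{14})$ and a lower bound of $\Omega(\sqrt s)$. Ghosh, Maitra and Roy [GMR26] give $\tilde O(s^4)$ and $\Omega(s)$. The companion problem from [GOSSW11], testing Fourier dimension, was recently settled up to lower-order factors by Chen [Che26].

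**Tolerant testing.** Wimmer and Yoshida [WY13] distinguish distance $\varepsilon/3$ from distance $\varepsilon$ with polynomially many queries. Additive estimation of the distance follows from the framework of Hatami and Lovett [HL13], which gives no polynomial bound.

**Euclidean distance.** Near-linear bounds are known for the $\ell_2$ distance to *real-valued* sparse functions [YZ20, GR25]. These do not solve our problem, because rounding a sparse real function to a Boolean one can destroy its sparsity.

**Booleanity.** Gur and Tamuz [GT13] asked how many queries are needed to decide whether an $s$-sparse real function is Boolean. They proved bounds of $O(s^2)$ and $\Omega(s)$. Haviv and Regev [HR15] proved $O(s\log^2s)$, and an $\Omega(s\log s)$ bound for non-adaptive one-sided algorithms.

### Our results

**Theorem 1.** There is a non-adaptive $\varepsilon$-tester for $\mathcal S_s$ with $O(s\log s+1/\varepsilon)$ queries and running time $n\cdot\operatorname{poly}(s/\varepsilon)$. There is also a non-adaptive tester with $O(s\log^2s+1/\varepsilon)$ queries that never rejects a member of $\mathcal S_s$.

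**Theorem 2.** Let $s$ be sufficiently large and $n\ge2\log s+5$. Allow adaptivity and two-sided error.

(a) If $2^{-n}\le\varepsilon\le1/(4s)$, the query complexity of $\varepsilon$-testing $\mathcal S_s$ is $\Theta(s\log s+1/\varepsilon)$.

(b) The query complexity of deciding whether an $s$-sparse real function is Boolean is $\Theta(s\log s)$.

**Theorem 3.** Let $\mathcal C\subseteq\mathcal S_s$ be a nonempty class closed under composition with affine maps $\mathbb F_2^a\to\mathbb F_2^b$, for example $\mathcal S_s$ itself. For Boolean $f$, one can estimate $\operatorname{dist}(f,\mathcal C)$ to within $\pm\varepsilon$, with probability at least $2/3$, using
$$O\big(\varepsilon^{-2}\,s\log^2s\,\log(s/\varepsilon)\big)$$
non-adaptive queries.

In the *distribution-free* model, distance is measured under an unknown distribution $D$ from which the tester may draw samples.

**Theorem 4.** The class $\mathcal S_s$ has a distribution-free $\varepsilon$-tester with $O(s\log s+s/\varepsilon)$ queries and $O(1/\varepsilon)$ samples. For $\varepsilon=1/10$ and $n$ sufficiently large in terms of $s$, every such tester uses $\Omega(s/\log^4s)$ queries and samples in total.

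**Scope of the lower bounds.** Our uniform-distribution lower bound covers only $\varepsilon\le1/(4s)$. For constant $\varepsilon$, Theorem 1 is within a factor $O(\log s)$ of the $\Omega(s)$ bound stated in [GMR26]. We do not verify or use that bound. It would imply the lower bound in Theorem 4, for which we give an independent proof.

### The idea

Bshouty's junta tester [Bsh19] hashes the variables into blocks, so that each block holds at most one relevant variable. It never identifies that variable. It checks, to constant accuracy, that each relevant block behaves like a literal. Self-correction turns these approximate literals into exact ones, and a final comparison is made at accuracy $\varepsilon$.

We hash frequencies instead, using the coset hashing of [GOSSW11]. If a block holds one frequency, then its coefficient in a translate of $f$ is a multiple of a character of the translation. That character plays the role of Bshouty's literal.

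Two further ingredients are needed. First, we check and correct all blocks together, as a single group-valued homomorphism. Second, we choose the group so that the corrected function is exactly Boolean. All of this takes place in the analysis. The tester itself only restricts $f$ to a small random subspace and learns it there, as Haviv and Regev [HR15] do for inputs promised to be sparse.

## 2. Preliminaries

We use the following standard facts.

**(F1)** If $A(h)=x_0+Lh$ is affine, then
$$\widehat{f\circ A}(\beta)=\sum_{\alpha:\,L^{\mathsf T}\alpha=\beta}\hat f(\alpha)\chi_\alpha(x_0).$$
In particular, $\mathcal S_s$ is closed under composition with affine maps.

**(F2)** A nonzero $k$-sparse real function is nonzero on at least a $1/k$ fraction of its domain (the uncertainty principle). Hence distinct $s$-sparse functions have distance at least $1/(2s)$.

**(F3)** If $g\in\mathcal S_s$, then $\sum_\alpha|\hat g(\alpha)|\le\sqrt s$.

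**(F4)** A uniformly random affine map $A:\mathbb F_2^M\to\mathbb F_2^n$ sends any three distinct points to independent uniform points. So if $e:\mathbb F_2^n\to[0,1]$ has mean $\mu$, the average of $e\circ A$ has expectation $\mu$ and variance at most $\mu2^{-M}$.

We also use four published theorems.

**Homomorphism testing** ([BLR93]; see [Gol17, Chapter 2]). Let $K$ be a finite abelian group and $\sigma:\mathbb F_2^n\to K$. If $\Pr_{z,z'}[\sigma(z+z')\ne\sigma(z)\sigma(z')]\le\theta<1/6$, then $\sigma$ is within distance $2\theta$ of a homomorphism.

**Sparse recovery** ([CP11, Theorem 1.1], applied to characters as in [Ye26]). Fix an $s$-sparse $G:\mathbb F_2^M\to\mathbb R$ and draw $CsM$ independent uniform points, where $C$ is an absolute constant. With probability at least $1-5\cdot2^{-M}-e^{-10}$, the function $G$ is the unique minimizer of $\sum_\beta|\hat H(\beta)|$ among functions $H$ that agree with $G$ on these points.

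**List size** ([HR15, Theorem 1.1]). At most $2^{C'\rho Ms\log s}$ members of $\mathcal S_s$ lie within distance $\rho$ of any given function on $\mathbb F_2^M$, where $C'$ is an absolute constant.

**Dimension** ([San19]). There is an integer $R=O(\sqrt s\log s)$ such that the spectrum of every member of $\mathcal S_s$ spans a space of dimension at most $R$.

Finally, we borrow a notion from additive combinatorics. For $S\subseteq\mathbb F_2^m$, a map $\phi:S\to\mathbb F_2^d$ is a *Freiman map* if
$$\beta_1+\beta_2+\beta_3+\beta_4=0\quad\Longrightarrow\quad\phi(\beta_1)+\phi(\beta_2)+\phi(\beta_3)+\phi(\beta_4)=0$$
for all $\beta_i\in S$. A *four-sum* of a set is a sum of four of its elements, with repetition allowed. Every sum of two elements is a four-sum.

**Lemma 5 (lifting).** Suppose $\sum_{\beta\in S}a_\beta\chi_\beta$ is Boolean and $\phi:S\to\mathbb F_2^d$ is a Freiman map. Then
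$$g(h,z)=\sum_{\beta\in S}a_\beta\chi_\beta(h)\chi_{\phi(\beta)}(z)$$
is Boolean.

*Proof.* The vector $\phi(\beta)+\phi(\beta')$ depends only on $\xi=\beta+\beta'$. Call it $\psi(\xi)$, and note that $\psi(0)=0$. Then
$$g(h,z)^2=\sum_{\xi\in S+S}\chi_\xi(h)\chi_{\psi(\xi)}(z)\sum_{\beta+\beta'=\xi}a_\beta a_{\beta'}.$$
The original function squares to 1, so the inner sum is 1 for $\xi=0$ and 0 otherwise. ∎

## 3. The restriction theorem

Set
$$\eta=\frac1{200},\quad \delta=\min\Big\{\frac\varepsilon2,\frac\eta{4s}\Big\},\quad m=\Big\lceil\log\frac{s^4}\eta\Big\rceil,\quad t=\Big\lceil\log\frac{100}\varepsilon\Big\rceil,\quad M=m+t.$$

**Theorem 6.** Let $f:\mathbb F_2^n\to\{\pm1\}$ satisfy $\operatorname{dist}(f,\mathcal S_s)\ge\varepsilon$. For a uniformly random affine map $A:\mathbb F_2^M\to\mathbb F_2^n$,
$$\Pr_A\big[\operatorname{dist}(f\circ A,\mathcal S_s)>\delta\big]\ge\eta.$$

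*Proof.* Suppose not. Write $A(h,u)=Lh+B(u)$. Here $L:\mathbb F_2^m\to\mathbb F_2^n$ is linear, $B:\mathbb F_2^t\to\mathbb F_2^n$ is affine, and the two are independent and uniform. Put $F=f\circ A$.

With probability at least $1-\eta$, there is $G\in\mathcal S_s$ with $\operatorname{dist}(F,G)\le\delta$. It is unique by (F2).

**Step 1: each block holds at most one frequency.** Let $E$ be the event that $G$ exists and no nonzero four-sum of its spectrum lies in $\{0\}\times\mathbb F_2^t$.

Replace $A$ by $A\circ T$, where $T$ is an independent uniform invertible linear map. This preserves the distribution of $A$ and replaces $G$ by $G\circ T$. Each nonzero four-sum becomes a uniform nonzero vector, which lies in $\{0\}\times\mathbb F_2^t$ with probability at most $2^{-m}$. Therefore
$$\Pr[\neg E]\le\eta+s^42^{-m}\le2\eta.$$

On $E$, distinct frequencies of $G$ have distinct first components, and we can write
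$$G(h,u)=\sum_{\beta\in S}b_\beta\,\chi_{\gamma(\beta)}(u)\,\chi_\beta(h),\tag{1}$$
where all $b_\beta\ne0$ and $\gamma:S\to\mathbb F_2^t$ is a Freiman map.

**Step 2: the blocks behave like characters.** Given $L$ and $x\in\mathbb F_2^n$, consider the function $h\mapsto f(x+Lh)$. By (F2), at most one member of $\mathcal S_s$ is at distance less than $1/(4s)$ from it. If there is one, let $c(x)$ be its vector of Fourier coefficients. The partial function $c$ depends on $L$ but not on $B$.

For $S\subseteq\mathbb F_2^m$, let $K(S)$ be the group of sign vectors $\tau\in\{\pm1\}^S$ such that $\tau_{\beta_1}\tau_{\beta_2}\tau_{\beta_3}\tau_{\beta_4}=1$ whenever $\beta_1+\beta_2+\beta_3+\beta_4=0$.

Given $y_0,y_1,y_2$, put $y_3=y_0+y_1+y_2$. Call the triple *coherent* if:

- the vectors $c(y_0),\dots,c(y_3)$ are defined and have a common support $S$; and
- the coordinatewise ratios $\tau^{(i)}=c(y_i)/c(y_0)$ on $S$ lie in $K(S)$ and satisfy $\tau^{(3)}=\tau^{(1)}\tau^{(2)}$.

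On $E$, call $u$ *clean* if $\operatorname{dist}(F(\cdot,u),G(\cdot,u))<1/(4s)$. By Markov's inequality, the fraction of unclean $u$ is at most $4s\delta\le\eta$. For clean $u$, the vector $c(B(u))$ is the coefficient vector of $G(\cdot,u)$.

Choose distinct $u_0,u_1,u_2$ uniformly, and let $u_3$ be their sum. Each $u_i$ is uniform. If $E$ holds and all four are clean, then (1) shows that $(B(u_0),B(u_1),B(u_2))$ is coherent. By (F4), this triple is uniform and independent of $L$. Hence
$$\Pr_{L,y_0,y_1,y_2}[\text{incoherent}]\le2\eta+4\eta=6\eta.$$
By averaging, we can fix $L$, and then $y_0$, so that
$$\Pr_B[\neg E]\le8\eta\qquad\text{and}\qquad\Pr_{y_1,y_2}[\text{incoherent}]\le8\eta.\tag{2}$$

**Step 3: correct all blocks at once.** Let $a=c(y_0)$, and let $S_0$ be its support. Call $z$ *regular* if $c(y_0+z)$ is defined, has support $S_0$, and satisfies $c(y_0+z)/a\in K(S_0)$. Let $\sigma(z)$ be this ratio for regular $z$, and the identity of $K(S_0)$ otherwise.

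By (2), at most an $8\eta$ fraction of the points $z$ are irregular, and
$$\Pr[\sigma(z+z')\ne\sigma(z)\sigma(z')]\le8\eta<1/6.$$
So $\sigma$ is within distance $16\eta$ of a homomorphism $\Lambda:\mathbb F_2^n\to K(S_0)$.

Each coordinate of $\Lambda$ is a character, say $\Lambda(z)_\beta=\chi_{\phi(\beta)}(z)$. Every value of $\Lambda$ lies in $K(S_0)$, so $\phi:S_0\to\mathbb F_2^n$ is a Freiman map. By Lemma 5,
$$g(h,x)=\sum_{\beta\in S_0}a_\beta\,\chi_\beta(h)\,\chi_{\phi(\beta)}(x+y_0)$$
is Boolean.

Call $x$ *good* if $c(x)$ is defined and is the coefficient vector of $g(\cdot,x)$. All but a $24\eta$ fraction of the points $x$ are good.

**Step 4: the final comparison.** Put
$$e(x)=\Pr_h[f(x+Lh)\ne g(h,x)],\qquad\mu=\mathbb E_x\,e(x).$$
For each $h$ we have $g(h,\cdot)\in\mathcal S_s$, and every translate of $f$ is $\varepsilon$-far from $\mathcal S_s$. Thus $\mu\ge\varepsilon$.

The functions $g$ and $e$ do not depend on $B$. For random $B$:

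- $E$ fails with probability at most $8\eta$, by (2).
- More than a quarter of the $u$ have $B(u)$ not good with probability at most $96\eta$, by Markov's inequality.
- $\mathbb E_u\,e(B(u))\le\mu/2$ with probability at most $4/(\mu2^t)\le0.04$, by (F4) and Chebyshev's inequality.

These probabilities sum to less than 1. Fix $B$ avoiding all three events. More than half of the $u$ are then clean and have $B(u)$ good. For each such $u$,
$$G(\cdot,u)=g(\cdot,B(u)).\tag{3}$$

Fix $\beta\in\mathbb F_2^m$. On either side of (3), the coefficient of $\chi_\beta(h)$ is, as a function of $u$, a real multiple of one character. The difference of these two coefficients is 2-sparse and vanishes on more than half of its domain. By (F2), it vanishes identically.

So (3) holds for every $u$, which gives
$$\mu/2<\mathbb E_u\,e(B(u))=\operatorname{dist}(F,G)\le\delta\le\varepsilon/2.$$
This contradicts $\mu\ge\varepsilon$. ∎

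## 4. Proof of Theorem 1

Keep the parameters of Section 3. Run 500 independent rounds of the following procedure, and accept if no round rejects.

1. Choose a uniform affine map $A:\mathbb F_2^M\to\mathbb F_2^n$, and put $F=f\circ A$.
2. Query $F$ at $CsM$ uniform points. By linear programming, find a function $H$ that agrees with the answers and minimizes $\sum_\beta|\hat H(\beta)|$. Reject if $H\notin\mathcal S_s$.
3. Query $F$ at $\lceil1/\delta\rceil$ fresh uniform points. Reject if $F$ and $H$ disagree at any of them.

If $f\in\mathcal S_s$, then $F\in\mathcal S_s$. Since $2^M\ge320000$, sparse recovery gives $H=F$ in every round, except with probability at most $500(5\cdot2^{-M}+e^{-10})<1/3$.

If $f$ is $\varepsilon$-far, Theorem 6 shows that each round rejects with probability at least $\eta/2=1/400$. The tester therefore accepts with probability at most $e^{-5/4}<1/3$.

The queries are non-adaptive, and their number is $O(sM+1/\delta)$. For every $w\ge1$,
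$$w\log(1/\varepsilon)=w\log w+w\log\frac1{w\varepsilon}\le w\log w+\frac1\varepsilon.\tag{4}$$
Taking $w=s$ gives the bound $O(s\log s+1/\varepsilon)$. The time bound holds because $2^M=O(s^4/\varepsilon)$.

**One-sided error.** Replace steps 2 and 3 as follows. Query $F$ at $q=\lceil2C'Ms\log s+2/\delta\rceil$ uniform points, and reject if no member of $\mathcal S_s$ on $\mathbb F_2^M$ agrees with all the answers. Members of $\mathcal S_s$ are never rejected.

Suppose $\operatorname{dist}(F,\mathcal S_s)>\delta$. Group the members of $\mathcal S_s$ according to the interval $(2^j\delta,2^{j+1}\delta]$ that contains their distance from $F$. By the list-size theorem, the probability that some member agrees with all the answers is at most
$$\sum_{j\ge0}2^{C'2^{j+1}\delta Ms\log s}\,e^{-2^j\delta q}\le\sum_{j\ge0}e^{-2^{j+1}}<\frac12.$$
So each round again rejects a far function with probability at least $\eta/2$. Taking $w=s\log s$ in (4) gives $q=O(s\log^2s+1/\varepsilon)$. ∎

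## 5. Proof of Theorem 2

### Upper bounds

The upper bound in (a) is Theorem 1. For (b), we combine the restriction step of [HR15] with sparse recovery.

Suppose $p$ is $s$-sparse and not Boolean. Then $p^2-1$ is nonzero and $s^2$-sparse, so $p$ is non-Boolean on at least a $1/s^2$ fraction of the points. Take a random affine map $A$ whose domain has dimension $\lceil\log(100s^2)\rceil$. By (F4), $p\circ A$ is non-Boolean with probability at least $0.99$. Recover $p\circ A$ with $O(s\log s)$ queries, and accept if the result is Boolean.

### The $\Omega(s\log s)$ lower bound

We use the two-subspace instances of [HR15], with a new analysis that handles adaptivity and two-sided error.

Choose $K=2^k$ with $4K\le s<8K$, and write $\tilde x=(1,x)\in\mathbb F_2^{n+1}$. Let $\pi_1,\pi_2:\mathbb F_2^{n+1}\to\mathbb F_2^k$ be independent uniform linear maps. Independently of these, choose linear forms $\rho_1,\rho_2$ in one of two ways.

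- **Yes:** $\rho_1$ is uniform, and $\rho_2$ is $\rho_1$ plus the first coordinate.
- **No:** $\rho_1$ and $\rho_2$ are independent and uniform.

Define
$$A_i=\{x:\pi_i\tilde x=0,\ \rho_i\tilde x=0\},\qquad p=1-2(\mathbf 1_{A_1}+\mathbf 1_{A_2}),\qquad f=1-2\cdot\mathbf 1_{A_1\cup A_2}.$$
Each $\mathbf 1_{A_i}$ is a combination of at most $2K$ characters, including the trivial one. So $p$ is always $s$-sparse.

In the Yes case, $A_1$ and $A_2$ are disjoint, so $f=p\in\mathcal S_s$.

In the No case, the $2k+2$ defining affine forms have independent linear parts with probability at least $1-2^{2k+2-n}>0.99$. Then $A_1\cap A_2$ has density $1/(4K^2)$, so $p$ is not Boolean. By (F2), for large $s$,
$$\operatorname{dist}(f,\mathcal S_s)\ge\frac1{2s}-\frac1{4K^2}\ge\frac1{4s}.$$

It therefore suffices to show that $q\le\frac18K\ln K$ queries distinguish the two cases with advantage $o(1)$. We may assume that the algorithm is deterministic and never repeats a query.

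We give it a stronger oracle. On query $x$, for each $i$, the oracle reports whether $\pi_i\tilde x=0$. If so, we call $x$ an *$i$-hit*, and the oracle also reports $\rho_i\tilde x$. These answers determine both $f(x)$ and $p(x)$. Let $V_i$ be the span of the vectors $\tilde x$ over the $i$-hits so far.

For fixed subspaces with $V_1\cap V_2=\{0\}$, the restrictions $\rho_1|_{V_1}$ and $\rho_2|_{V_2}$ are independent and uniform in both cases. Thus every transcript ending with $V_1\cap V_2=\{0\}$ has the same probability in both cases. The advantage is at most the probability, in the No case, that $V_1\cap V_2$ becomes nonzero.

To bound this probability, fix $\rho_1$ and $\rho_2$. Call an $i$-hit *new* if $\tilde x$ was not already in $V_i$. The *pattern* of an initial part of the run is the set $P\subseteq[q]\times\{1,2\}$ of times and indices of its new hits.

The pattern determines the queries and answers in that part, because a query that is not a new $i$-hit is an $i$-hit exactly when $\tilde x\in V_i$. A given pattern $P$ requires each $\pi_i$ to vanish on a specified linearly independent set, and the two sets have total size $|P|$. So $P$ occurs with probability at most $K^{-|P|}$.

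Consider the first query $x$ after which $V_1\cap V_2\ne\{0\}$. Let $P$ be the pattern before it, and put $j=|P|$. There are two possibilities.

- The query is a new hit for both indices. There are at most $q$ choices for its time.
- It is a new hit for exactly one index. Then $\tilde x\in V_1+V_2$ held before the query. The pattern $P$ determines this space, which has at most $2^j$ elements. It also determines all queries up to the next new hit. Since queries are distinct, there are at most $2^{j+1}$ choices of time and index.

A union bound over the extended patterns gives probability at most
$$\sum_{j\ge0}\binom{2q}{j}K^{-j}\Big(\frac q{K^2}+\frac{2^{j+1}}K\Big)\le\Big(\frac q{K^2}+\frac2K\Big)e^{4q/K}=O\Big(\frac{\ln K}{\sqrt K}\Big).$$
This proves the $\Omega(s\log s)$ bound in both (a) and (b).

### The $\Omega(1/\varepsilon)$ lower bound

Let $f$ equal $-1$ exactly on a random translate of a subspace of density $\mu\in[\varepsilon,2\varepsilon)$. Its distance from the constant 1 is $\mu$. By (F2), its distance from any other member of $\mathcal S_s$ is at least $1/(s+1)-2\varepsilon\ge\varepsilon$. Yet $q$ queries distinguish $f$ from the constant 1 with advantage at most $2q\varepsilon$. ∎

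## 6. Proof of Theorem 3

We show that a restriction to about $\sqrt s$ dimensions preserves the distance, and that only $2^{\tilde O(s)}$ sparse Boolean functions exist in that dimension. Random linear compression is used in a similar way for Fourier dimension in [Che26].

**Lemma 7.** For every $N$, at most $2^{O(s\log s)+RN}$ functions on $\mathbb F_2^N$ belong to $\mathcal S_s$.

*Proof.* Let $m_0=\lceil4\log s\rceil+1$. A real space of functions of dimension at most $s$ contains at most $2^s$ Boolean functions, since its members are determined by their values at some $s$ points. So at most $2^{sm_0+s}$ functions on $\mathbb F_2^{m_0}$ belong to $\mathcal S_s$.

Let $G\in\mathcal S_s$ be defined on $\mathbb F_2^N$. By a union bound, some linear map $P:\mathbb F_2^N\to\mathbb F_2^{m_0}$ sends no nonzero four-sum of the spectrum of $G$ to zero. Put $G_0=G\circ P^{\mathsf T}\in\mathcal S_s$. Then $P$ maps the spectrum of $G$ bijectively onto the spectrum $S$ of $G_0$. Its inverse $\phi:S\to\mathbb F_2^N$ is a Freiman map, and the pair $(G_0,\phi)$ determines $G$.

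Each coordinate of $\phi$ lies in the vector space of Freiman maps $S\to\mathbb F_2$. Let $\Phi=(\phi_1,\dots,\phi_d)$ list a basis of this space. Applying Lemma 5 to $G_0$ and $\Phi$ gives a member of $\mathcal S_s$ with spectrum $\{(\beta,\Phi(\beta)):\beta\in S\}$. This set has rank at least $d$, so $d\le R$ by the dimension theorem. Hence each $G_0$ admits at most $2^{RN}$ choices of $\phi$. ∎

Put
$$\tau=\frac{\varepsilon^2}{25s},\qquad N=\lceil(2R+8)\log(2/\tau)\rceil.$$
We may assume $n\ge N+7$ by adding dummy variables. This preserves $\operatorname{dist}(f,\mathcal C)$, because $\mathcal C$ is closed under adding and fixing variables.

**Lemma 8.** For a uniform affine map $A:\mathbb F_2^N\to\mathbb F_2^n$, with probability at least $0.96$,
$$|\operatorname{dist}(f\circ A,\mathcal C)-\operatorname{dist}(f,\mathcal C)|\le\varepsilon/2.$$

*Proof.* Write $A(h)=x_0+Lh$. Let $\Gamma=\{\alpha:|\hat f(\alpha)|\ge\tau\}$, and split $f=f_1+f_2$, where $f_1$ is the part of the Fourier expansion supported on $\Gamma$. Parseval's identity gives
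$$|\Gamma|\le\tau^{-2},\qquad\|f_2\|_\infty\le1+1/\tau\le2/\tau,\qquad\sum_\alpha\hat f_2(\alpha)^4\le\tau^2.$$

Each of the following holds with probability at least $0.99$.

1. $\operatorname{dist}(f\circ A,\mathcal C)\le\operatorname{dist}(f,\mathcal C)+\varepsilon/2$.
2. $L^{\mathsf T}$ is surjective.
3. $L^{\mathsf T}$ sends no nonzero sum of at most $R+1$ elements of $\Gamma$ to zero.
4. Every Fourier coefficient of $f_2\circ A$ has absolute value at most $4\sqrt\tau$.

For item 1, apply (F4) to the set where $f$ differs from a nearest member of $\mathcal C$. Item 2 fails with probability at most $2^{N-n}$. Item 3 fails with probability at most $(1+\tau^{-2})^{R+1}2^{-N}\le(\tau/2)^6$.

For item 4, use the identity
$$\sum_\beta\hat H(\beta)^4=\mathbb E\,H(h_0)H(h_1)H(h_2)H(h_0+h_1+h_2).$$
Applying (F4) when $h_0,h_1,h_2$ are distinct gives
$$\mathbb E_A\sum_\beta\widehat{f_2\circ A}(\beta)^4\le\tau^2+3\cdot2^{-N}(2/\tau)^4\le2\tau^2.$$
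Item 4 now follows from Markov's inequality.

Assume all four items hold. Take any $G\in\mathcal C$ on $\mathbb F_2^N$. Let $W$ be the span of its spectrum, so $\dim W\le R$, and put
$$\Gamma_W=\{\alpha\in\Gamma:L^{\mathsf T}\alpha\in W\}.$$
By item 3, every independent subset of $\Gamma$ of size at most $R+1$ has an independent image. So $\Gamma_W$ has rank at most $R$, and $L^{\mathsf T}$ is injective on its span. By item 2, there is then a linear map $J:\mathbb F_2^N\to\mathbb F_2^n$ with $L^{\mathsf T}J=I$ and $JL^{\mathsf T}\alpha=\alpha$ for all $\alpha\in\Gamma_W$.

Define $g(x)=G(J^{\mathsf T}(x+x_0))$, which belongs to $\mathcal C$. For $\alpha\in\Gamma$ and $\beta\in W$, we have $L^{\mathsf T}\alpha=\beta$ if and only if $\alpha=J\beta$. Writing $\langle u,v\rangle=\mathbb E[uv]$, (F1) gives
$$\langle G,f_1\circ A\rangle=\sum_{\beta\in W}\hat G(\beta)\hat f_1(J\beta)\chi_{J\beta}(x_0)=\langle g,f_1\rangle.$$
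By (F3) and item 4,
$$|\langle G,f_2\circ A\rangle|+|\langle g,f_2\rangle|\le4\sqrt{s\tau}+\tau\sqrt s\le\varepsilon.$$
For Boolean functions, $\langle u,v\rangle=1-2\operatorname{dist}(u,v)$. Hence $\operatorname{dist}(f,g)\le\operatorname{dist}(f\circ A,G)+\varepsilon/2$. Together with item 1, this proves the lemma. ∎

To prove Theorem 3, choose $A$ and query $f\circ A$ at $O((s\log s+RN)/\varepsilon^2)$ uniform points. Output the least empirical error of a member of $\mathcal C$ on $\mathbb F_2^N$.

By Lemma 7, Hoeffding's inequality and a union bound, all empirical errors are accurate to within $\varepsilon/2$ with probability at least $0.9$. Lemma 8 then gives total error at most $\varepsilon$. Finally, $RN=O(s\log^2s\,\log(s/\varepsilon))$. ∎

## 7. Proof of Theorem 4

### Upper bound

We combine Theorem 1 with self-correction, following Halevy and Kushilevitz [HK07].

Let $d=\lfloor\log s\rfloor+1\ge2$, so that $s<2^d\le2s$. Suppose a Boolean function on $\mathbb F_2^d$ takes the value $-1$ an odd number of times. Then so does its product with any character. Since $2^{d-1}$ is even, none of these products is balanced, and all $2^d$ Fourier coefficients are nonzero. By (F1), we obtain the known identity
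$$\prod_{h\in\mathbb F_2^d}g(x+Lh)=1\tag{5}$$
for every $g\in\mathcal S_s$, every $x$ and every linear $L$.

First run the tester of Theorem 1 with distance parameter $1/(4s)$, and reject if it rejects. Then repeat the following $\lceil4/\varepsilon\rceil$ times: draw $x\sim D$ and a uniform $L$, and reject if $f$ violates (5). Members of $\mathcal S_s$ always pass this second stage.

Suppose $f$ is $\varepsilon$-far under $D$. If $\operatorname{dist}(f,\mathcal S_s)\ge1/(4s)$, the first stage rejects with probability at least $2/3$. Otherwise, take $g\in\mathcal S_s$ with $\operatorname{dist}(f,g)<1/(4s)$.

With probability at least $\varepsilon$, we have $f(x)\ne g(x)$. Given $x$, each point $x+Lh$ with $h\ne0$ is uniform, so $f$ and $g$ agree on all these points with probability at least $1/2$. Each repetition thus rejects with probability at least $\varepsilon/2$, and the second stage rejects with probability at least $1-e^{-2}$. The total number of queries is $O(s\log s+s/\varepsilon)$.

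### Lower bound

Assume $s$ is large, and now put $d=\lceil\log s\rceil$. Choose $r=2^\ell$ with $8d^2<r\le16d^2$, and $K=2^k$ with $rK\le s<2rK$. Below, $o(1)$ refers to $n\to\infty$ with $s$ fixed.

For $i\in\mathbb F_2^\ell$, choose affine maps $\pi_i:\mathbb F_2^n\to\mathbb F_2^k$ in one of two ways.

- **Yes:** $\pi_i=(\rho+i,\pi_i')$. Here $\rho$ maps to $\mathbb F_2^\ell$, each $\pi_i'$ maps to $\mathbb F_2^{k-\ell}$, and all are independent uniform affine maps.
- **No:** the $\pi_i$ are independent and uniform.

Let $A_i=\pi_i^{-1}(0)$, and let $f$ equal $-1$ exactly on $\bigcup_iA_i$. With probability $1/2$, the distribution $D$ outputs a uniform point. Otherwise it outputs a uniform point of a random $A_i$. If some $A_i$ is empty, which has probability $o(1)$, let $D$ be uniform.

In the Yes case the $A_i$ are disjoint, so $f=1-2\sum_i\mathbf 1_{A_i}\in\mathcal S_s$.

**No instances are far.** We use the polynomial method, in the style of [NS94, Raz03]. With probability $1-o(1)$, the joint map $(\pi_i)_i$ is surjective. Assume this, and suppose that some $g\in\mathcal S_s$ has $\Pr_D[f\ne g]<1/10$. Then
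$$\mathbb E\,g-\frac1r\sum_i\mathbb E[g\mid A_i]\ge2-\frac{2r}K-\frac25\ge1,\tag{6}$$
where expectations are uniform. Define
$$w_\lambda(x)=\prod_i\big(1-\lambda+\lambda K\mathbf 1_{A_i}(x)\big)=\prod_i\Big(1+\lambda\sum_{\beta\ne0}\chi_\beta(\pi_i(x))\Big),$$
and let $P(\lambda)=\mathbb E[g\,w_\lambda]$. This polynomial has three properties.

- For $\lambda\in[0,1]$, the function $w_\lambda$ is nonnegative with mean 1. So $|P(\lambda)|\le1$.
- By (6), $|P'(0)|\ge r$.
- By surjectivity, distinct terms in the expansion of $w_\lambda$ involve distinct characters. By (F3), the absolute values of the coefficients of $P$ sum to at most $\sqrt s$.

Let $Q$ be the truncation of $P$ to degree at most $d$. On $[0,1/2]$ we have $|Q|\le1+2^{-d}\sqrt s\le2$. The Markov brothers' inequality says that $\max_I|Q'|\le(2d^2/|I|)\max_I|Q|$ on any interval $I$. So $|P'(0)|=|Q'(0)|\le8d^2<r$, a contradiction.

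**The two cases look alike.** Suppose a tester uses at most $q\le s$ queries and samples. Give it, for each $i$, a list $X_i$ of $q$ independent uniform points of $A_i$. From these lists it can simulate its samples.

Compare this with a second experiment: first choose all $rq$ points uniformly, then choose the maps conditioned on $\pi_i$ vanishing on $X_i$ for every $i$. If the points are affinely dependent, choose the maps arbitrarily.

For affinely independent points, the conditioning event has probability $K^{-rq}$ in both the Yes and No cases. So every consistent outcome with affinely independent points and with each $\pi_i$ surjective has probability
$$\Pr[\text{maps}]\cdot(K/2^n)^{rq}$$
in both experiments. Such outcomes have total probability $1-o(1)$. We may therefore work in the second experiment, where the lists have the same distribution in the Yes and No cases.

Fix affinely independent lists, and let $Y$ be the union of the affine spans of the individual $X_i$. In both cases, $f=-1$ on $Y$. For fixed $x\notin Y$, we have $\Pr[f(x)=-1]\le r/K$ in both cases:

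- In the No case, each $\pi_i(x)$ is uniform.
- In the Yes case, only the index $i=\rho(x)$ can contribute, and each $\pi_i'(x)$ is uniform and independent of $\rho$.

Thus, in either case, except with probability $qr/K$, the run is the same as on the function $1-2\cdot\mathbf 1_Y$. The distinguishing advantage is at most $2qr/K+o(1)$. A correct tester therefore needs
$$q=\Omega(K/r)=\Omega(s/\log^4s).\qquad∎$$
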